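\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\hfr}{\mathfrak h}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Lc}{\mathcal L}

\title[Flexibility of the length spectrum]{Flexibility of the unmarked length spectrum for negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The length set of a closed manifold is the set of lengths of its closed geodesics, without marking or multiplicity. We prove that for every finite $k$ the length set of a negatively curved $C^k$ metric is flexible, once the dimension is large in terms of $k$ and the pinching. After a $C^k$-small conformal change, the long primitive lengths can be made to equal any prescribed set with suitable exponentially small gaps.

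It follows that local rigidity of the length set fails on a dense set of such metrics, and that closed negatively curved $C^k$ manifolds of different dimensions can have the same length set.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,\gfr)$ be a closed, connected, negatively curved manifold with fundamental group $G$. Recording the length of the closed geodesic in each non-trivial conjugacy class of $G$ gives the marked length spectrum $\ell_\gfr$. Burns and Katok \cite{BK} conjectured that $\ell_\gfr$ determines $\gfr$ up to isometry. This is known for surfaces \cite{Otal,Croke}, within a conformal class \cite{Katok}, and locally in all dimensions \cite{GL}.

One would like to know how much of this information is really needed. A first way to weaken it is to discard conjugacy classes. Dilsavor and Marshall Reber \cite{DMR} showed that the lengths on any set of positive upper density determine $\ell_\gfr$. Cantrell \cite{Cantrell} extended this to sets whose density decays more slowly than $T^{-1/2}$, and linked further progress to the arithmetic of the lengths.

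A second way is to keep all the lengths and discard the marking. What remains is the \emph{length set}
\[
\Lc(\gfr)=\{\ell_\gfr[g] : g\in G,\ g\ne 1\}\subset\R .
\]
It does not determine $\gfr$, by the examples of Vign\'eras \cite{Vigneras} and Sunada \cite{Sunada}; see also \cite{LMNR}. These examples come from arithmetic or from finite covers, and local results have pointed towards rigidity. There are no non-trivial smooth deformations preserving the length set \cite{GK,CS}, and local rigidity of the unmarked spectrum is conjectured for smooth metrics \cite[Conjecture 1.1]{Humbert}. Humbert \cite{Humbert} has recently proved such a result at hyperbolic surfaces. DeWitt, Durham, Marshall Reber and O'Hare \cite{DDMO} proved one for sufficiently regular metrics with exponentially separated lengths, a condition which Drach and Kaloshin \cite{DK} showed to be prevalent. This leads to the following question:\\

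\textit{Which sets of real numbers are length sets of negatively curved metrics? Does the length set always determine the metric locally, or at least the dimension of the manifold?}\\

We show that in finite regularity it determines neither. Throughout, $k\ge2$ is an integer, $b>1$, and $C_0=10^{10}$; we have not tried to optimise constants. A metric is \emph{$b$-pinched} if its sectional curvatures lie in $(-b^2,-1)$. Rescaled hyperbolic manifolds give examples in every dimension.

\begin{theorem}\label{thm.local}
Let $M$ be a closed manifold of dimension $n\ge (C_0bk)^2$. The space of $b$-pinched $C^k$ metrics on $M$ contains a dense set of metrics $\gfr$ with the following property. Every $C^k$ neighbourhood of $\gfr$ contains uncountably many pairwise non-isometric metrics, all conformal to $\gfr$, with length set $\Lc(\gfr)$.
\end{theorem}

In particular there is no $k$ for which the length set is locally rigid among $C^k$ metrics in all dimensions.

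\begin{theorem}\label{thm.dim}
For each $k$ and all sufficiently large $n$ there are closed manifolds of dimensions $n$ and $n+1$, with negatively curved $C^k$ metrics, that have the same length set.
\end{theorem}

Both results come from a theorem which prescribes the lengths. Call an unbounded set $\Theta=\{\theta_1<\theta_2<\cdots\}$ \emph{$K$-regular} if
\[
e^{-2K\theta_i}\le\theta_{i+1}-\theta_i\le e^{-K\theta_i}\quad\text{for all large } i.
\]
An example is $\{\frac{2}{3K}\log m: m=2,3,\dots\}$. Closed geodesics are unoriented in what follows.

\begin{theorem}\label{thm.main}
Let $(M,\gfr)$ be a smooth, closed, $b$-pinched $n$-manifold. Suppose that $K\ge C_0bk^2$ and $n\ge C_0bK$, and let $\Theta_0\subseteq\Theta$ be $K$-regular. For every $\epsilon>0$ there are $T>0$, a finite set $F\subset(0,T)$ and a continuous map $\omega\mapsto u_\omega$ from $\{0,1\}^{\mathbb N}$ to the $\epsilon$-ball of $C^k(M)$ such that:
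\begin{enumerate}
\item the metrics $e^{2u_\omega}\gfr$ are $b$-pinched and have pairwise distinct marked length spectra;
\item for each of them, the set of lengths of primitive closed geodesics is exactly $F\cup(\Theta\cap[T,\infty))$; and,
\item each number in $(\Theta\setminus\Theta_0)\cap[T,\infty)$ is the length of exactly one primitive closed geodesic.
\end{enumerate}
\end{theorem}

We can choose $\Theta_0$ to have exponentially decaying density in $\Theta$. The metrics then also have equal multiplicities at all but an exponentially small proportion of their distinct primitive lengths.

\begin{remark}
These results have two real limitations. We do not match all multiplicities, and the metrics are not claimed to be $C^\infty$. So we do not settle the local rigidity conjecture for smooth metrics. Our examples have distinct marked length spectra and are consistent with the Burns--Katok conjecture.
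\end{remark}

The dimension enters as follows. A $C^k$-bounded perturbation in a ball of radius $\rho$ can change a length by about $\rho^{k+1}$. However, the proportion of closed geodesics that meet the ball is governed by a power of $\rho$ that grows with $n$. In high dimensions the lengths can therefore be moved almost independently. At each scale we make a random perturbation which pulls distinct closed geodesics apart and spreads their lengths over very short intervals. We then round the shortest untreated lengths into $\Theta$ and never disturb them again.

Adjusting a length inside a ball that avoids other closed geodesics is a known device. Schenck \cite{Schenck} used it quantitatively to create exponential gaps; see also \cite{DJ,DK}. The new point is that the adjustment can be made larger than the spacing between lengths, so that every element of $\Theta$ can be reached.

\subsection*{Organisation of the paper.}
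Section \ref{sec.prelim} collects background from geometry and probability. In Section \ref{sec.fam} we construct the families of geodesics whose lengths will fill $\Theta$. The random perturbations are studied in Section \ref{sec.random}, and the three theorems are proved in Section \ref{sec.proofs}.

\section{Preliminaries}\label{sec.prelim}
Fix a smooth, closed, $b$-pinched manifold $(M,\gfr)$. Call $e^{2u}\gfr$ \emph{nearby} if $u\in C^3(M)$ and $\|u\|_{C^2}<\epsilon_0$. Here $\epsilon_0$ is so small that all metrics with $\|u\|_{C^2}<\epsilon_0$ are $b$-pinched and $1.01$-bi-Lipschitz to $\gfr$. Norms, balls and normal coordinates are those of $\gfr$.

The constants $C,c>0$ may depend on $(M,\gfr)$, $k$, $K$ and other fixed choices. They never depend on the nearby metric, the conjugacy class or the stage of the construction. We use the same letter for a conjugacy class and for its closed geodesic in the metric under discussion.

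\subsection{Conformal perturbations}
\begin{lemma}\label{lem.var}
Let $\hfr_s=e^{2s\phi}\hfr$, $0\le s\le1$, be nearby metrics and let $\gamma_s$ be their closed geodesics in a fixed class. Then $\frac{d}{ds}\ell_{\hfr_s}(\gamma)=\int_{\gamma_s}\phi$, and the normal velocity $V$ of $\gamma_s$ satisfies
\begin{equation}\label{eq.jacobi}
V''+R(V,\dot\gamma_s)\dot\gamma_s=\nabla^\perp\phi
\end{equation}
in the metric $\hfr_s$. The geodesic and its tangent direction move by at most $C\|\phi\|_{C^1}$. If $\phi$ vanishes near $\gamma_0$ then $\gamma_s=\gamma_0$.
\end{lemma}
\begin{proof}
In negative curvature closed geodesics are non-degenerate and unique in their classes. This gives differentiability in $s$ and the last claim. The formula for the length is the first variation. A curve is a geodesic of $e^{2\psi}\hfr_s$ exactly when its $\hfr_s$-curvature vector is $\nabla^\perp\psi$, and differentiating gives \eqref{eq.jacobi}. Since the curvature is below $-1$,
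\[
\tfrac12(|V|^2)''\ge |V|^2-|\nabla\phi||V|.
\]
Evaluating at a maximum of $|V|$ gives $|V|\le C\|\phi\|_{C^1}$. Equation \eqref{eq.jacobi} then bounds $V''$, and hence $V'$.
\end{proof}

\begin{lemma}\label{lem.green}
Let $\gamma$ be a closed geodesic of a nearby metric and let $\lambda$ be small. There is a symmetric operator $A$ on $\dot\gamma(0)^\perp$, with $c\le A\le C$, such that the following holds. If $V$ is a periodic normal field and $P=V''+R(V,\dot\gamma)\dot\gamma$ is supported in $[-\lambda,\lambda]$, then in a parallel frame
\[
V(s)=-A\int P+O(\lambda\|P\|_{L^1})\quad\text{for }|s|\le\lambda .
\]
\end{lemma}
\begin{proof}
The index form on periodic normal fields is uniformly equivalent to the square of the $H^1$ norm. Let $\mathcal G(\cdot,s')\xi$ represent the functional $Y\mapsto\langle Y(s'),\xi\rangle$ with respect to this form. Then $V(s)=-\int\mathcal G(s,s')P(s')\,ds'$ and $\mathcal G(s,s')^*=\mathcal G(s',s)$. The norm of the functional is comparable to $|\xi|$. So $\mathcal G$ is bounded and $A=\mathcal G(0,0)$ satisfies $c\le A\le C$. Off the diagonal $\mathcal G$ solves the Jacobi equation in each variable, so it is uniformly Lipschitz.
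\end{proof}

\subsection{Comparison geometry}
We use the following standard facts in the universal cover of a nearby metric. The first two are Jacobi field comparisons.
\begin{enumerate}[(G1)]
\item Suppose that an arc of length $\mu\le1$ of a geodesic $\sigma$ lies within $\eta$ of a geodesic $\sigma'$. Then the points of $\sigma$ within distance $T$ of this arc lie within $C\eta\mu^{-1}e^{bT}$ of $\sigma'$.
\item Suppose that two segments have initial points within $\eta\le D$ and final points within $D$. Then the point of the first at distances $s$ and $s'$ from its ends lies within $C_D(\eta e^{-s}+e^{-s'})$ of the second.
\item There is $\epsilon_1>0$ such that lifts of closed geodesics of lengths $\ell,\ell'$ which stay $\epsilon_1$-close for time $\ell+\ell'+1$ coincide.
\end{enumerate}
For (G3), the commutator of the two deck transformations moves a point by less than the systole, and so it is trivial.

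Fix a base point $o$ in the universal cover and put $|a|=d_\gfr(o,ao)$ for $a\in G$. By \cite{Coornaert} and volume comparison, the volume entropy $h$ of $\gfr$ satisfies
\begin{equation}\label{eq.count}
ce^{hT}\le\#\{a\in G:|a|\le T\}\le Ce^{hT},\qquad n-1\le h\le b(n-1).
\end{equation}
In particular at most $Ce^{hT}$ conjugacy classes have $\gfr$-length at most $T$.

\subsection{Probability}
Let $Y$ be a function of independent random variables, and suppose that changing the $i$-th variable changes $Y$ by at most $\beta_i$. The Efron--Stein inequality \cite{ES} gives
\begin{equation}\label{eq.ES}
\operatorname{Var}Y\le\sum_i\beta_i^2 .
\end{equation}

\begin{lemma}\label{lem.dio}
For almost every $x\in\R^{25}$ and all large integers $Q$, the numbers $q\cdot x$ with $q\in\{1,\dots,Q\}^{25}$ meet every arc of length $2Q^{-11}$ in $\R/\Z$.
\end{lemma}
\begin{proof}
Take $x$ uniform in the unit cube. The $Q^{24}$ numbers with $q_1=1$ are uniform modulo $1$ and pairwise independent. Cut $\R/\Z$ into $Q^{11}$ equal arcs. By Chebyshev's inequality a given arc is missed with probability at most $Q^{-13}$, so some arc is missed with probability at most $Q^{-2}$. Now apply the Borel--Cantelli lemma.
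\end{proof}

\section{Families of closed geodesics}\label{sec.fam}
Fix $26$ distinct primitive closed geodesics, represented by $f_0,\dots,f_{25}\in G$ and of lengths $\ell_0,\dots,\ell_{25}$. Let $\Cc\subset M$ be their union. Each has a point lying on none of the others, so their lengths can be varied independently by small conformal changes. After a smooth and arbitrarily $C^k$-small conformal change of $\gfr$, we may therefore assume that $x=(\ell_i/\ell_0)_{i=1}^{25}$ satisfies Lemma \ref{lem.dio}.

For a small fixed $r>0$ put
\[
\Omega(s)=\{x\in M: d(x,\Cc)>sr\}.
\]
By expansivity we can choose $r$ so that every closed $\gfr$-geodesic not contained in $\Cc$ meets $\Omega(6)$. After decreasing $\epsilon_0$, Lemma \ref{lem.var} shows that
\begin{equation}\label{eq.visit}
\text{the geodesics in these classes meet $\Omega(5)$ in every nearby metric.}
\end{equation}
Call a nearby metric \emph{admissible} if it equals $\gfr$ outside $\Omega(1)$. All admissible metrics give the same geodesic and the same length to each $f_i$.

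Let $t$ be a large integer and $N=t/1000$. Let $\mathcal A$ be the set of $a\in G$ such that $N-D\le|a|\le N$ and the Gromov products at $o$ of $a^{\pm1}o$ with the fixed points of the $f_i$ are all at most $D$. By \eqref{eq.count}, these conditions exclude at most $Ce^{h(N-D)}$ elements of the ball of radius $N$. So we can fix $D$ with $\#\mathcal A\ge ce^{hN}$.

Let $\Ic_t$ be the set of tuples $(a_i,p_i)_{i=0}^{25}$ with $a_i\in\mathcal A$, $p_i\in\Z$ and
\[
0.9t\le p_0\ell_0\le t+1,\qquad N\le p_i\ell_i\le 2N\quad(i\ge1).
\]
To such a tuple we associate the conjugacy class of
\[
f_0^{p_0}a_0f_1^{p_1}a_1\cdots f_{25}^{p_{25}}a_{25}.
\]
We speak of the geodesic and the length of a member of $\Ic_t$. Proportions always count tuples.

\begin{proposition}\label{prop.fam}
The following hold for all large $t$ and all admissible metrics.
\begin{enumerate}
\item Each member of $\Ic_t$ is primitive and has length at most $1.1t$. Its geodesic has an arc of length $t/2$ outside $\Omega(1)$.
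\item Each interval of length $t^{-10}$ in $[t,t+1]$ contains the lengths of a proportion at least $t^{-27}$ of $\Ic_t$.
\item If $B(z,2\rho)\subset\Omega(1)$ and $\rho$ is small, then the proportion of $\Ic_t$ whose geodesic meets $B(z,2\rho)$ is at most $Ct^2e^{-hm}$, where
\[
m=\frac1{4b}\min\{\log(1/\rho),N\}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
The word defining a member gives a periodic broken geodesic. Its pieces are long and the Gromov products at its corners are bounded. It therefore stays within distance $C$ of the axis, in every nearby metric. By (G2), along the piece $f_i^{p_i}$ the axis is within $Ce^{-s}$ of a lift of the geodesic of $f_i$, where $s$ is the distance to the ends of the piece.

(1) This description gives the length bound and the required arc. If the class were a proper power, its root would have length at most $0.55t$. The axis follows a lift of the geodesic of $f_0$ within $\epsilon_1$ for time $0.8t$, so by (G3) it would equal that lift. But it also follows a lift of the geodesic of $f_1$ for time $N-C$. This contradicts (G3).

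(2) Inserting or deleting one loop of $f_i$ in the middle of the piece $f_i^{p_i}$ changes the length of a curve by $\pm\ell_i+O(e^{-N/2})$. Closed geodesics minimise length in their classes. So increasing $p_i$ by one increases the length of the class by $\ell_i+O(e^{-N/2})$. The length of a member is thus
\[
L(a_0,\dots,a_{25})+\sum_ip_i\ell_i+O(te^{-N/2}),\qquad -C\le L\le30N.
\]
Fix the $a_i$ and an interval as in the statement. By Lemma \ref{lem.dio} we can choose $p_1,\dots,p_{25}$ in the allowed range so that $L+\sum_{i\ge1}p_i\ell_i$ is within $Ct^{-11}$ of the midpoint of the interval, modulo $\ell_0$. This sum lies in $[0,0.08t]$, so the required value of $p_0$ is also allowed. There are at most $Ct^{26}$ choices of exponents, and (2) follows.

(3) The geodesic can meet $\Omega(1)$ only within bounded distance of one of the pieces $a_i$. Fix $i$ and all entries of the tuple other than $a=a_i$. Fix also the position $s\in[0,N]$ along this piece at which the ball is met, up to an error $C$. There are $O(N)$ such positions. Reversing the orientation if necessary, assume $s\ge N/2$. We can write $a=a'a''a'''$, with $a'o$ and $a'a''o$ within $C$ of $[o,ao]$ and
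\[
|a'|\le s-m+C,\qquad |a''|\le m+C,\qquad |a'''|\le N-s+C.
\]
We claim that $a'''$ determines $a''$ up to $CN$ possibilities.

Translate the axis by $(a'a'')^{-1}$. It now passes within $2\rho$ of a lift $\tilde z$ of $z$ at bounded distance from $o$, and there are boundedly many such lifts. In the forward direction it passes within $C$ of $a'''f_{i+1}^{p_{i+1}}o$ (indices modulo $26$), which is at distance at least $N/2$ from $o$. By (G2), two such axes with the same $\tilde z$ and $a'''$ are within $C(\rho+e^{-N/2})$ along a unit arc near $\tilde z$. By (G1) and the choice of $m$, they stay within $C$ for time $2m$ in the backward direction. Hence $(a'')^{-1}o$ lies within $C$ of a fixed segment of length $2m$. This proves the claim.

By \eqref{eq.count} there are at most $CN^2e^{h(N-m)}$ possibilities for $a$. Dividing by $\#\mathcal A$ gives (3).
\end{proof}

\section{Random perturbations}\label{sec.random}
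From now on $K\ge C_0bk^2$ and $n\ge C_0bK$. Let $1/w_0$ be a very large integer, and for $j\ge0$ set
\[
w_j=w_0^{10^j},\qquad \rho_j=w_j^{1/(10k)},\qquad \lambda_j=\rho_j^{1/4},
\]
\[
S_j=\frac{\log(1/w_j)}{1000bk},\qquad T_j=\Big\lceil\frac{30\log(1/w_j)}{K}\Big\rceil .
\]
Put $\Omega_j=\Omega(3-2^{-j})$ for $j\ge-1$. At stage $j$ we will separate the geodesics of length up to $S_j$, while leaving those of length below $T_j$ untouched. Let $l$ be the least integer with $10^l\ge200k$. Then
\begin{equation}\label{eq.scales}
e^{bS_j}=\rho_j^{-1/100},\qquad 2T_{j+1}\le10^{-l}S_j,\qquad w_{j-l}^4\ge\rho_j^{1/5}\quad(j\ge l).
\end{equation}
The estimates below hold for all $j$ once $w_0$ is small enough.

A metric is \emph{$j$-separated} if there are no points $x\in\gamma\cap\Omega_j$ and $x'\in\gamma'$ with $d(x,x')<w_j^4$, for distinct primitive classes $\gamma,\gamma'$ of $\gfr$-length at most $S_j$.

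A metric has \emph{property $D_j(\eta,\kappa)$} if the following holds for every integer $t$ with $\max\{1/w_0,T_j\}\le t\le1/w_j$. Each interval of length $\eta$ in $[t,t+1]$ contains the lengths of a proportion at least $\kappa$ of $\Ic_t$.

For the rest of this section fix $j$ and write $w,\rho,\lambda$ for $w_j,\rho_j,\lambda_j$. Let $\hfr=e^{2u}\gfr$ be nearby, with $\|u\|_{C^2}<\epsilon_0/2$. Let $\Fc$ be a possibly empty set of primitive closed geodesics of $\hfr$, which we call \emph{frozen}. We assume that their lengths are less than $T_j$ and that
\begin{equation}\label{eq.frozen}
\text{each ball $B(x,3\lambda)$ with $x\in\Omega_{j-1}$ meets at most one member of $\Fc$.}
\end{equation}

\subsection{The construction}
Fix a small $\epsilon_2>0$, independent of $j$ and $w_0$; it is specified in the proof of Proposition \ref{prop.sep}. Let $Z$ be a maximal $\epsilon_2\rho$-separated set among the points of $\Omega(3/2)$ at distance at least $5\rho$ from every frozen geodesic. Fix a smooth function $\chi\ge0$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $y_z$ denote normal coordinates at $z$ and put $\chi_z=\chi(|y_z|/\rho)$. We define
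\[
\phi=\sum_{z\in Z}\chi_z\cdot\big(\alpha_z+\langle v_z,y_z\rangle\big),
\]
where the coefficients are independent and distributed as follows:
\begin{itemize}
\item $v_z$ is uniform in the ball of radius $w^3$ in $\R^n$;
\item with probability $w^2$, $\alpha_z$ is uniform in $[-w\rho^{-2},w\rho^{-2}]$, and otherwise $\alpha_z=0$.
\end{itemize}
The $v_z$ will separate the geodesics and the $\alpha_z$ will spread their lengths.

The function $\phi$ vanishes near the frozen geodesics and outside $\Omega(1)$. The balls $B(z,2\rho)$ have bounded overlap, so
\[
\|\phi\|_{C^k}\le Cw\rho^{-k-2}\le w^{1/2}.
\]
By Lemma \ref{lem.var} every closed geodesic moves by at most $Cw^{1/2}$, which is much less than $\epsilon_2\rho$. In particular, \emph{if an $\hfr$-geodesic misses $B(z,2\rho)$, then the perturbed geodesic and its length do not depend on $(\alpha_z,v_z)$.}

We first check that the frozen geodesics leave us enough room.

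\begin{lemma}\label{lem.room}
\begin{enumerate}
\item Let $\gamma\ne\gamma'$ be primitive classes of $\gfr$-length at most $S_j$, with $\gamma\notin\Fc$. Let $J$ be an arc of $\gamma$, of length between $\lambda/2$ and $\lambda$, which comes within $\lambda$ of $\Omega_j$. Then there is $z\in Z$ within $\epsilon_2\rho$ of $J$ such that $\gamma'$ misses $B(z,2\rho)$ and $\gamma$ passes through this ball only once.
\item Suppose that $\hfr$ is admissible and $t\ge\max\{1/w_0,T_j\}$. Then every member of $\Ic_t$ with length in $[t,t+1]$ passes within $\epsilon_2\rho$ of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The arc $J$ lies in $\Omega_{j-1}\cap\Omega(3/2)$. By \eqref{eq.frozen} at most one frozen geodesic comes within $\lambda$ of it. Lift $J$ to the universal cover. Consider the lifts of this frozen geodesic, of $\gamma$ and of $\gamma'$, other than the line containing $J$. At most $CS_j$ of them come within distance $1$ of $J$.

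For each of these lines, the points of $J$ within $10\rho$ of it form an arc, of length $\mu$ say. By (G3) the two lines cannot stay $\epsilon_1$-close for time $4S_j$. So (G1) and \eqref{eq.scales} give
\begin{equation}\label{eq.mu}
\mu\le C\rho e^{2bS_j}=C\rho^{0.98}.
\end{equation}
These arcs have total length less than $\lambda/2$, so they miss some point of $J$. By maximality there is $z\in Z$ within $\epsilon_2\rho$ of this point, and $z$ is as required.

(2) The geodesic $\gamma$ in question is primitive and is not frozen. If $t+1\le S_j/2$, apply the argument of (1) to any short arc meeting $\Omega(5)$.

Otherwise $t/2\ge2T_j$ by \eqref{eq.scales}. By Proposition \ref{prop.fam}(1) and \eqref{eq.visit}, $\gamma$ has an arc of length $2T_j$ outside $\Omega(4)$ which ends on the boundary of $\Omega(4)$. Let $J$ be its final subarc of length $\lambda$. Again at most one frozen geodesic comes within $\lambda$ of $J$, and it is not contained in $\Cc$. If one of its lifts violated \eqref{eq.mu} for a suitable $C$, then by (G1) it would follow the whole arc within $r/2$. The arc is longer than its period, so this frozen geodesic would miss $\Omega(5)$. This contradicts \eqref{eq.visit}. Hence \eqref{eq.mu} holds and we conclude as before.
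\end{proof}

\subsection{Separating the geodesics}
\begin{proposition}\label{prop.sep}
The metric $e^{2\phi}\hfr$ is $j$-separated with probability at least $2/3$.
\end{proposition}
\begin{proof}
Frozen geodesics do not move, so pairs of them are dealt with by \eqref{eq.frozen}. Consider any other pair $\gamma\ne\gamma'$ of $\gfr$-length at most $S_j$, labelled so that $\gamma\notin\Fc$. Cut $\gamma$ into arcs of length between $\lambda/2$ and $\lambda$. Only the arcs $J$ that come within $\lambda$ of $\Omega_j$ matter. Fix one, take $z$ from Lemma \ref{lem.room}(1), and work in the coordinates $y_z$.

Let $e$ be the direction of $\gamma$ at its closest point to $z$, and let $v$ be the component of $v_z$ orthogonal to $e$. Fix all the random variables other than $v$. The perturbed $\gamma'$ is then fixed, and we cover it by $CS_jw^{-4}$ balls of radius $w^4$. Let $q$ be the centre of one of them, with $d(q,z)\le2\lambda$. Let $x(v)$ be the point at which the perturbed $\gamma$, continued from $J$, crosses the hyperplane $q+e^\perp$. We claim that
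\begin{equation}\label{eq.mono}
\langle Dx(v)\xi,\xi\rangle\le-c\rho|\xi|^2\quad\text{for all $v$ and all }\xi\in e^\perp .
\end{equation}

By \eqref{eq.jacobi}, varying $v$ in the direction $\xi$ gives the normal velocity $V$ with forcing term
\[
P=\chi_z\nabla^\perp\langle\xi,y_z\rangle+\langle\xi,y_z\rangle\nabla^\perp\chi_z .
\]
This is supported on a single arc. The arc has bounded curvature, has direction $e+O(\rho)$ and passes within $2\epsilon_2\rho$ of $z$. On it the second term is $O(\epsilon_2|\xi|)$. So $\|P\|_{L^1}\le C\rho|\xi|$ and
\[
\int P=\nu\rho\,\xi+O(\epsilon_2\rho|\xi|)\quad\text{for a number }\nu\in[c,C].
\]
Near $J$ the geodesic has direction $e+O(\lambda)$. Hence $Dx(v)\xi$ differs from the value of $V$ at $x(v)$ by $O(\lambda\rho|\xi|)$. Lemma \ref{lem.green} now gives
\[
Dx(v)\xi=-\nu\rho A\xi+O\big((\epsilon_2+\lambda)\rho|\xi|\big).
\]
The constants here do not depend on $\epsilon_2$, and we fix $\epsilon_2$ so small that \eqref{eq.mono} follows.

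The variable $v$ ranges over a convex set. By \eqref{eq.mono}, the set of $v$ with $|x(v)-q|\le Cw^4$ has diameter at most $Cw^4/\rho$. By Fubini's theorem, the perturbed $J$ comes within $w^4$ of the perturbed $\gamma'$ with probability at most
\[
CS_jw^{-4}(w/\rho)^{n-1}.
\]
There are at most $CS_j/\lambda$ arcs. By \eqref{eq.count} and \eqref{eq.scales} there are at most $Ce^{2hS_j}\le w^{-n/100}$ pairs. The total probability of failure is at most $w^{n/2-n/100-5}<1/3$.
\end{proof}

\subsection{Spreading the lengths}
\begin{proposition}\label{prop.spread}
If $\hfr$ is admissible and has property $D_j(w,w^{100})$, then $e^{2\phi}\hfr$ has property $D_j(w^{700},w^{803})$ with probability at least $2/3$.
\end{proposition}
\begin{proof}
Fix $t$ in the relevant range and cut $[t,t+1]$ into intervals of length $w^{700}/2$. Let $I'$ be the interior of one of them, and let $I\subset[t,t+1]$ be an interval of length $w$ containing $I'$. Let $Y$ be the proportion of $\Ic_t$ whose new length lies in $I'$.

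We first bound the mean of $Y$. Take a member $\gamma$ whose $\hfr$-length lies in $I$, and take $z$ from Lemma \ref{lem.room}(2). The geodesic meets at most $Ct/\rho\le C/(w\rho)$ of the balls $B(z',2\rho)$. So with probability at least $1/2$ we have $\alpha_{z'}=0$ for all of these balls with $z'\ne z$. Condition on this event and on all the variables except $\alpha_z$.

When $\alpha_z=0$ the length of $\gamma$ has changed by at most $Cw^3t\le w$. By Lemma \ref{lem.var} its derivative with respect to $\alpha_z$ lies between $\rho/2$ and $3/w$. As $\alpha_z$ runs over $[-w\rho^{-2},w\rho^{-2}]$ the length therefore sweeps across $I'$, and it lies in $I'$ for a set of $\alpha_z$ of measure at least $w^{701}/6$. Thus the new length of $\gamma$ lies in $I'$ with probability at least
\[
\frac12\cdot w^2\cdot\frac{w^{701}/6}{2w\rho^{-2}}\ge2w^{703}.
\]
It follows that $\mathbb EY\ge2w^{803}$.

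We now bound the variance. Let $\beta_z$ be the proportion of $\Ic_t$ whose $\hfr$-geodesic meets $B(z,2\rho)$. Changing $(\alpha_z,v_z)$ changes $Y$ by at most $\beta_z$, and $\sum_z\beta_z\le Ct/\rho$. Since $t\ge T_j$, the number $m$ in Proposition \ref{prop.fam}(3) is at least $\log(1/w)/(200bK)$. Also $h\ge n-1\ge10^9bK$. Hence $\beta_z\le w^{6000}$ for every $z$, and \eqref{eq.ES} gives $\operatorname{Var}Y\le w^{5000}$.

By Chebyshev's inequality, $Y<w^{803}$ with probability at most $w^{3000}$. There are at most $2w^{-701}$ pairs $(t,I')$, and every interval of length $w^{700}$ in $[t,t+1]$ contains some $I'$. This concludes the proof.
\end{proof}

\section{Prescribing the length set}\label{sec.proofs}
We now have what we need for the main construction.

\begin{proof}[Proof of Theorem \ref{thm.main}]
Make the preliminary change of $\gfr$ from Section \ref{sec.fam} and fix a small $w_0$. Choose $j_0>l$ so that $T_{j_0}\ge1/w_0$ and so that the gap conditions on $\Theta$ and $\Theta_0$ hold for all gaps meeting $[T_{j_0},\infty)$. Fix a sequence $\omega=(\omega_j)_{j>j_0}$ of zeros and ones.

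Starting from $\gfr_0=\gfr$, we construct smooth admissible metrics
\begin{equation}\label{eq.stages}
\gfr_j'=e^{2\phi_j}\gfr_j,\qquad\gfr_{j+1}=e^{2\psi_j}\gfr_j',\qquad\|\phi_j\|_{C^k}\le w_j^{1/2},\quad\|\psi_j\|_{C^k}\le w_j^{20},
\end{equation}
and increasing sets $\Fc_j$ of primitive classes, with $\Fc_j=\emptyset$ for $j\le j_0$. They will have the following properties:
\begin{enumerate}[(i)]
\item $\gfr_j$ has property $D_j(w_j,w_j^{100})$;
\item $\gfr_j'$ is $j$-separated and has property $D_j(w_j^{700},w_j^{803})$;
\item the members of $\Fc_j$ have $\gfr_j$-length less than $T_j$, and $\phi_j$ and $\psi_j$ vanish near their geodesics.
\end{enumerate}
Property (i) holds for $j=0$ by Proposition \ref{prop.fam}(2). Suppose that we have reached $\gfr_j$ and $\Fc_j$, and write $w=w_j$.\\

\textit{Step 1: The random perturbation.}
Let $j>l$. We claim that in $\gfr_j$, and in any $\gfr_j'$ satisfying \eqref{eq.stages},
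\begin{equation}\label{eq.iso}
\begin{gathered}
\text{each ball $B(x,3\lambda_j)$ with $x\in\Omega_{j-1}$ meets at most one}\\
\text{primitive closed geodesic of length at most $T_{j+1}$.}
\end{gathered}
\end{equation}
By \eqref{eq.scales} such geodesics have $\gfr$-length at most $S_{j-l}$. The perturbations made since $\gfr'_{j-l}$ have total $C^1$ norm at most $2w_{j-l}^5$. Suppose that two of these geodesics met the ball. By Lemma \ref{lem.var} and \eqref{eq.scales}, in the metric $\gfr'_{j-l}$ they would have points of $\Omega_{j-l}$ at distance at most
\[
6\lambda_j+Cw_{j-l}^5<w_{j-l}^4 .
\]
This contradicts (ii) at stage $j-l$ and proves the claim.

In particular $\hfr=\gfr_j$ and $\Fc=\Fc_j$ satisfy \eqref{eq.frozen} for every $j$. By Propositions \ref{prop.sep} and \ref{prop.spread} we can choose $\phi_j$ so that (ii) holds.\\

\textit{Step 2: Choosing the new lengths.}
For $j\le j_0$ put $\psi_j=0$. For $j\ge j_0$ let $\Fc_{j+1}$ be the set of primitive classes of $\gfr_j'$-length less than $T_{j+1}$. In particular $\Fc_{j_0+1}$ contains the geodesics in $\Cc$.

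Now let $j>j_0$, and call the members of $\Fc_{j+1}\setminus\Fc_j$ \emph{new}. Their $\gfr'_{j-1}$-lengths were at least $T_j$, so their present lengths are at least $T_j-1$. In the range $[T_j-2,T_{j+1}]$, the gaps of $\Theta_0$ are at most $w^{29}/2$ and those of $\Theta$ are at least $w^{601}$. We assign a target to each new class.

For each $\theta\in\Theta\cap[T_j,T_{j+1})$, property (ii) provides a primitive class whose length lies in $[T_j,T_{j+1})$ and is within $2w^{700}$ of $\theta$. This class is new, and we give it the target $\theta$. Distinct values of $\theta$ use distinct classes.

Next, (ii) provides a further new class whose length is within $w^{700}$ of the midpoint of a gap of $\Theta$ near $T_j+1/2$. Its target is the largest element of $\Theta_0$ below its length if $\omega_j=0$, and the second largest if $\omega_j=1$.

The target of every other new class is the largest element of $\Theta_0$ not exceeding its length. All targets are less than $T_{j+1}$, and each is within $w^{29}$ of the present length.\\

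\textit{Step 3: Realising the new lengths.}
On each new geodesic $\gamma$ choose a point $z_\gamma\in\Omega(5)$, using \eqref{eq.visit}. By \eqref{eq.iso} the ball $B(z_\gamma,3\lambda_j)$ meets no other member of $\Fc_{j+1}$. With the bump functions of radius $\rho_j$ from Section \ref{sec.random}, put
\[
\psi_j=\sum_{\gamma\text{ new}}s_\gamma\chi_{z_\gamma},\qquad |s_\gamma|\le w^{28}.
\]
The supports are disjoint, so $\|\psi_j\|_{C^k}\le Cw^{28}\rho_j^{-k}\le w^{20}$, and (iii) holds. Geodesics move by much less than $\rho_j$. So the length of a new class $\gamma$ depends only on $s_\gamma$, with derivative at least $\rho_j/2$. Since $w^{28}\rho_j/2>w^{29}$, we can choose $s_\gamma$ so that this length equals the target.\\

\textit{Step 4: Closing the induction.}
For $t\le1/w$, the function $\psi_j$ changes the lengths in $\Ic_t$ by at most $w^{18}$. So by (ii), every interval of length $w^{10}=w_{j+1}$ in $[t,t+1]$ contains the lengths of a proportion at least $w^{803}\ge w_{j+1}^{100}$ of $\Ic_t$. For $1/w<t\le1/w_{j+1}$ we have $t^{-10}\le w_{j+1}$ and $t^{-27}\ge w_{j+1}^{100}$, and we use Proposition \ref{prop.fam}(2) instead. Thus (i) holds at stage $j+1$.\\

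\textit{Step 5: The limit.}
Let $u_\omega$ be the sum of the preliminary change and $\sum_j(\phi_j+\psi_j)$. The series converges in $C^k$, and $\|u_\omega\|_{C^k}<\epsilon$ if the preliminary change and $w_0$ are small. The limit metric is $b$-pinched. Each class therefore contains one closed geodesic, which minimises length, and its length is the limit of the $\gfr_j$-lengths.

Every primitive class eventually enters some $\Fc_j$, and by (iii) its length does not change afterwards. Put $T=T_{j_0+1}$ and let $F$ be the finite set of final primitive lengths below $T$. These were all fixed by the end of stage $j_0+1$ and do not depend on $\omega$. Statements (2) and (3) now follow from the choice of targets.

Finally, make all choices at stage $j$ depend only on the terms $\omega_i$ with $i\le j$, and let $\omega_j$ enter only through the one target in Step 2. Then $\omega\mapsto u_\omega$ is continuous by \eqref{eq.stages}. If $\omega$ and $\omega'$ first differ at $j$, one class receives two different targets at that stage. The two marked length spectra are therefore distinct.
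\end{proof}

We finish by deducing the other two theorems.

\begin{proof}[Proof of Theorem \ref{thm.local}]
Smooth metrics are dense, so it suffices to show that the metrics given by Theorem \ref{thm.main} with $K=C_0bk^2$ have the stated property. The members of one family have the same primitive lengths, and hence the same length set. An isometry between two of them induces an automorphism of $G$ that carries one marked length spectrum to the other. As $\operatorname{Aut}(G)$ is countable, each isometry class contains only countably many members of the family. Every neighbourhood of a point of $\{0,1\}^{\mathbb N}$ is uncountable, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.dim}]
Cocompact arithmetic lattices of simplest type in $\operatorname{Isom}(\mathbb H^{n+1})$ contain cocompact hyperplane stabilisers. They are virtually compact special, and their quasiconvex subgroups are separable virtual retracts \cite{BHW,HW}. Virtually compact special hyperbolic groups are conjugacy separable \cite{MZ}. So there is a closed hyperbolic $(n+1)$-manifold $W$, with an embedded closed totally geodesic hypersurface $M$, such that $\Gamma=\pi_1(W)$ is conjugacy separable and there is a retraction $\varrho:\Gamma\to G=\pi_1(M)$. Rescale so that the curvature is $-2$. Take $b=2$, $K=C_0bk^2$ and $n\ge C_0bK$. We may assume that $k\ge3$.

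Let
\[
\Theta=\bigcup_{t=1}^\infty\{\theta\in[t,t+1):4^{Kt}\theta\in\Z\}.
\]
This set is $K$-regular and is closed under multiplication by positive integers. It contains all large multiples of any positive dyadic rational. Theorem \ref{thm.main} gives a small $u\in C^k(M)$ for which the corresponding metric on $M$ has length set $\Lc_M\supset\Theta\cap[T,\infty)$. Extend $u$ to a $C^k$-small function on $W$ that is constant along the normal geodesics near $M$. The hypersurface $M$ is still totally geodesic for the resulting nearby metric.

Starting from this metric, we repeat the construction above on $W$, with $\Cc=M$ and with the classes lying in $M$ omitted from the sets $\Fc_j$. We only want the other lengths to lie in $\Theta$, not to fill it. So we drop the families $\Ic_t$ and the properties $D_j$, and we round every new length down into $\Theta$. What remains uses only Lemma \ref{lem.room}(1), Proposition \ref{prop.sep} and \eqref{eq.visit}. The first two do not depend on the nature of $\Cc$. The last holds because the distance to $M$ is convex in a collar, so that no closed geodesic outside $M$ stays in the collar. At stage $j_0$ we also use Step 3 to move the lengths in $\Fc_{j_0+1}$ slightly down to dyadic rationals.

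We obtain a negatively curved $C^k$ metric on $W$ which is unchanged near $M$. The primitive closed geodesics not in $M$ have dyadic lengths, and all but finitely many of them have length in $\Theta\cap[T,\infty)$. By the properties of $\Theta$, only finitely many non-trivial conjugacy classes $[g_1],\dots,[g_m]$ of $\Gamma$ have length outside $\Lc_M$.

No $g_i$ is conjugate into $G$. By conjugacy separability there is a homomorphism $\pi$ from $\Gamma$ to a finite group such that $\pi(g_i)$ is not conjugate to $\pi(\varrho(g_i))$ for any $i$. The subgroup
\[
\Gamma'=\{g\in\Gamma:\pi(g)=\pi(\varrho(g))\}
\]
has finite index, contains $G$, and contains no conjugate of any $g_i$. The corresponding finite cover of $W$ therefore has length set exactly $\Lc_M$.
\end{proof}

\end{document}
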